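\documentclass[letterpaper, 11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=32mm, right=32mm, bottom=27mm]{geometry}
\usepackage{hyperref}

\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\Dl}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
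\newcommand{\ges}{\gtrsim}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1 \rangle}

\numberwithin{equation}{section}

\begin{document}
\baselineskip = 14pt

\title[2-$d$ Euler equations with logarithmically divergent vorticity]
{Global dynamics for the two-dimensional Euler equations with logarithmically divergent vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Euler equations on the two-dimensional torus with an initial vorticity which need not be a measure, but whose frequency truncations diverge only logarithmically. We obtain two results.
(i)~Suppose that the truncation at frequency $N$ is $O((\log N)^a)$ in $L^q$ with $a<1-\frac1q$. By running the $I$-method along a doubly exponential sequence of cutoffs, an idea of Gubinelli, Koch, Oh, and Tolomeo, we show that the Navier-Stokes solutions with this datum are strongly precompact in the energy space. Every inviscid limit is a global Euler solution which conserves the energy and transports the vorticity.
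(ii)~This applies almost surely when the vorticity is the Gaussian free field, namely, the Gaussian field with the Kraichnan-Batchelor $k^{-3}$ energy spectrum. In this case, we show that the cumulative spectrum persists at all times, with the same constant, up to the dissipation scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Euler equations with infinite enstrophy}

In \cite{Eyink}, Eyink investigated weak solutions with the regularity predicted for two-dimensional turbulence. The underlying equation, posed on $\T^2=(\R/2\pi\Z)^2$, is
\begin{align}
\begin{cases}
\dt \om + u\cdot\nb\om = \nu\Dl\om, \qquad u=\nb^\perp\Dl^{-1}\om,\\
\om|_{t=0}=\om_0,
\end{cases}
\quad (t,x)\in\R_+\times\T^2.
\label{E1}
\end{align}
This is the vorticity form of the Navier-Stokes equations when $\nu>0$ and of the Euler equations when $\nu=0$. All vorticities in this paper are real-valued with mean zero, and $u$ always denotes the velocity associated with $\om$. By a weak solution, we mean $u\in C(\R_+;L^2(\T^2))$ satisfying \eqref{E1} in the sense of distributions, with $u\cdot\nb\om$ read as $\curl\dv(u\otimes u)$.

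The theory of Kraichnan \cite{Kr1} and Batchelor \cite{Bat} predicts the energy spectrum $k^{-3}$ at small scales. In terms of the truncated enstrophy
\begin{align*}
Z_N(\om)=\sum_{|n|\le N}|\ft\om(n)|^2,
\end{align*}
this means that $Z_N(\om)\sim\log N$. Thus, the energy is finite, while the enstrophy diverges logarithmically. Eyink proved that inviscid limits solve the Euler equations, \emph{provided} that the Navier-Stokes solutions obey a $k^{-3}$ upper bound uniformly in $\nu$. This hypothesis concerns the solutions at positive times, and it leaves open whether initial data with this spectrum generate Euler solutions. The basic example is the Gaussian free field:
\begin{align}
\om_0=\sum_{n\in\Z^2\setminus\{0\}}\frac{g_n}{|n|}e^{in\cdot x},
\label{GFF}
\end{align}
where the $g_n$ are standard complex Gaussian random variables, independent except for the relation $g_{-n}=\overline{g_n}$. Almost surely, \eqref{GFF} is neither a function nor a measure. We solve the existence problem in two settings:

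\smallskip
\begin{itemize}
\item[(i)] For deterministic data which diverge logarithmically from $L^q(\T^2)$, we prove a bound uniform in $\nu$ and construct global energy-conserving solutions. See Subsection~\ref{SUBSEC:det}.

\smallskip
\item[(ii)] For random data such as \eqref{GFF}, we obtain global solutions almost surely, and for \eqref{GFF} we determine $Z_N(\om(t))$ to leading order. See Subsection~\ref{SUBSEC:ran}.
\end{itemize}
\smallskip

Let us review the known existence theory. Yudovich \cite{Yud} proved global well-posedness for bounded vorticity, and Vishik \cite{Vishik} treated certain unbounded functions in borderline Besov spaces. DiPerna and Majda \cite{DM} constructed global weak solutions for $\om_0\in L^p$, $p>1$. For such data, inviscid limits conserve the energy \cite{CLLS} and are Lagrangian \cite{CCS}. Delort \cite{Delort} and Vecchi and Wu \cite{VW} reached measures in $H^{-1}$ with nonnegative singular part; see the recent preprint \cite{Li} on signed measures. In all these works, the vorticity is at least a locally finite measure. The same is true of the radial example with infinite enstrophy studied in \cite{LMN} in connection with \cite{Eyink}.

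The results available beyond measures are of a different kind. For white noise vorticity, which has infinite energy, solutions are obtained from an invariant measure \cite{AC, Fla}. Baire category arguments give information on non-explicit residual sets of data; see \cite[Chapter 4]{Lions}. Convex integration yields solutions for every $u_0\in L^2$ \cite{Wie}, but they are only weakly continuous in time and their energy jumps at $t=0$. To our knowledge, neither strong compactness in the inviscid limit nor the existence of an energy-conserving solution was previously known for \eqref{GFF}.

\subsection{Global solutions for logarithmically divergent vorticity}
\label{SUBSEC:det}

Fix a radial function $\chi\in C^\infty_c(\R^2;[0,1])$ with $\chi=1$ on $\{|\xi|\le1\}$ and $\chi=0$ on $\{|\xi|\ge2\}$. Given a real number $N\ge 1$, we define the $I$-operator by
\[
\ft{I_Nf}(n)=\chi(n/N)\ft f(n),
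\]
and we set $I_\infty=\mathrm{Id}$. For $1<q<\infty$ and $a\ge0$, let $X^{q,a}$ be the space of mean-zero distributions with finite norm
\begin{align*}
\|\om\|_{X^{q,a}}=\sup_{N\ge2}\,(\log N)^{-a}\|I_N\om\|_{L^q(\T^2)}.
\end{align*}
The case $a=0$ is the DiPerna-Majda class. If $\om_0\in X^{q,a}$, then $u_0\in W^{s,q}(\T^2)$ for every $s<1$, and hence $u_0\in L^2(\T^2)$.

Given $\nu\in[0,1]$ and $M\in[2,\infty]$ with $(\nu,M)\ne(0,\infty)$, we denote by $\om^{\nu,M}$ the solution to \eqref{E1} with initial data $I_M\om_0$. For finite $M$, this is the global smooth solution. For $M=\infty$, it is the unique Leray solution, which we also denote by $\om^\nu$. See \cite{Lions, MB}. We call $u$ an \emph{inviscid limit} if
\[
u^{\nu_j,M_j}\longrightarrow u\quad\text{in }C(\R_+;L^2(\T^2))
\]
along some sequence $(\nu_j,M_j)\to(0,\infty)$. Here and below, spaces of continuous functions on $\R_+$ carry the topology of locally uniform convergence. This definition covers both the vanishing viscosity limit with fixed data and the approximation by smooth Euler flows.

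\begin{theorem}\label{THM:1}
Let $1<q<\infty$, $0\le a<1-\frac1q$, and $1<p<(1-a)q$. Given $\om_0\in X^{q,a}$, set $A=\|\om_0\|_{X^{q,a}}$.

\smallskip\noindent
\textup{(i)} There exists $C=C(p,q,a)$ such that
\begin{align}
\|\om^{\nu,M}(t)\|_{X^{p,a}}\le CA(1+At)^{\frac qp-1}
\label{main1}
\end{align}
for all $t\ge0$, uniformly in $\nu$ and $M$.

\smallskip\noindent
\textup{(ii)} The family $\{u^{\nu,M}\}$ is precompact in $C(\R_+;L^2\cap W^{s,p}(\T^2))$ for every $s<1$. Every inviscid limit $u$ is a global weak solution to the Euler equations with initial vorticity $\om_0$. It satisfies \eqref{main1} and $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$ for all $t\ge0$.

\smallskip\noindent
\textup{(iii)} Every inviscid limit has a unique measure-preserving flow $\Phi_t$. Each $\Phi_t$ is invertible up to null sets, and
\begin{align}
\om(t)=\lim_{N\to\infty}(I_N\om_0)\circ\Phi_t^{-1}
\label{main2}
\end{align}
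in the sense of distributions for every $t\ge0$.
\end{theorem}

The notion of a flow is recalled in Section \ref{SEC:2}.

The $L^p$-norms of the vorticity are formally conserved but infinite. This is the situation for which Colliander, Keel, Staffilani, Takaoka, and Tao \cite{CKSTT} designed the $I$-method, and it suggests that we study $\|I_N\om(t)\|_{L^p}$. There are two obstacles.

\smallskip
\begin{itemize}
\item[(i)] The commutator of $I_N$ with $u\cdot\nb$ gains no power of $N$. The direct bound on it is of order $(\log N)^{2a}$, which exceeds the quantity that we want to control.

\smallskip
\item[(ii)] This bound involves frequencies above $N$ and a larger Lebesgue exponent. Hence, no estimate closes at a single value of $N$.
\end{itemize}
\smallskip

Our starting point is the work \cite{GKOT} by Gubinelli, Koch, Oh, and Tolomeo on the cubic stochastic wave equation on $\T^2$, whose solution also diverges logarithmically from being a function. They do not keep $N$ fixed. The logarithmic divergence costs them at most a power of $N$ in one step, and they pay for it by passing to the next term of a sequence $N_k=N_0^{\sigma^k}$. We use this idea with
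\begin{align}
N_k=N_0^{4^k}.
\label{Nk}
\end{align}
In \cite{GKOT}, the index $k$ counts time intervals. Here, each step covers the entire time interval, and the iteration descends from infinite frequency.

The mechanism is as follows. A velocity gradient of size $(\log N)^a$ changes frequencies by a factor $\exp(t(\log N)^a)=N^{o(1)}$. Thus, it cannot carry vorticity from frequency $N_{k+1}$ down to frequency $N_k$. Our gradient has this size only in an integral sense, so there is an exceptional set, which we control by the logarithmic flow estimate of Crippa and De Lellis \cite{CDL}. Let $B_k$ denote the amount of vorticity, measured in $L^p$, which leaks across the gaps $[N_m,N_{m+1}]$, $m\ge k$. The leaked vorticity itself contributes to the velocity gradient, and we arrive at a Gronwall-type inequality in $k$ of the form
\begin{align*}
B_k-B_{k+1}\le C(A,T)\,(\log N_k)^{-\g}(1+B_{k+1})^{1-\frac pq},
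\qquad \g=1-a-\tfrac pq>0.
\end{align*}
See \eqref{K6}. The coefficients are summable thanks to the doubly exponential growth in \eqref{Nk}.

\begin{remark}\label{REM:Besov}
(i) By the Littlewood-Paley inequality, $B^0_{q,\infty}\subset X^{q,\frac12}$ for $2\le q<\infty$ and $B^0_{2,r}\subset X^{2,\frac12-\frac1r}$ for $2\le r<\infty$. Hence, Theorem \ref{THM:1} applies to every $\om_0$ in
\[
B^0_{q,\infty}(\T^2),\ q>2,\qquad\text{or}\qquad B^0_{2,r}(\T^2),\ r<\infty.
\]
The space $B^0_{2,\infty}$ proposed in \cite{Eyink} is the common endpoint of these two scales. Theorem~\ref{THM:1} does not cover all of it. Theorem \ref{THM:2} below covers each of its elements after a randomization of the phases.

\smallskip\noindent
(ii) If $u_0$ lies in the Zygmund class $B^1_{\infty,\infty}$, then $p$ and $q$ may be taken arbitrarily large. We obtain a global energy-conserving solution in $C(\R_+;C^\al(\T^2))$ for every $\al<1$.
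\end{remark}

\subsection{Random vorticity and the Kraichnan-Batchelor spectrum}
\label{SUBSEC:ran}

We next prescribe the spectrum and choose the phases at random. Let
\begin{align}
\om_0=\sum_{n\in\Z^2\setminus\{0\}}c_ng_ne^{in\cdot x},
\label{ran1}
\end{align}
where $c_n=c_{-n}\ge0$ are deterministic. The $g_n$ are independent except for the relation $g_{-n}=\overline{g_n}$, and they are either all standard complex Gaussian or all uniformly distributed on the unit circle. We assume that
\begin{align}
\sum_{|n|\le N}c_n^2\les(\log N)^\kappa,\qquad N\ge2,
\label{ran2}
\end{align}
for some $0\le\kappa<2$. The $k^{-3}$ spectrum corresponds to $\kappa=1$, and Kraichnan's logarithmically corrected spectrum \cite{Kr2} corresponds to $\kappa=\frac23$.

\begin{theorem}\label{THM:2}
Let $\om_0$ be as in \eqref{ran1} and \eqref{ran2}. Then, the following statements hold almost surely.

\smallskip\noindent
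\textup{(i)} The family $\{u^{\nu,M}\}$ is precompact in $C(\R_+;C^\al(\T^2))$ for every $0<\al<1$. Every inviscid limit is a global energy-conserving solution to the Euler equations and satisfies \eqref{main2}.

\smallskip\noindent
\textup{(ii)} Let $c_n=|n|^{-1}$, as in \eqref{GFF}. Given $T\ge1$ and $\eps>0$, there exists $C=C(\om_0,T,\eps)$ such that every inviscid limit satisfies
\begin{align}
\big|Z_N(\om(t))-2\pi\log N\big|\le C(\log N)^{\frac12+\eps}
\label{sp1}
\end{align}
for $2\le N<\infty$ and $0\le t\le T$. Moreover, the Navier-Stokes solutions satisfy
\begin{align}
\big|Z_N(\om^\nu(t))-2\pi\log N_\nu\big|\le C(\log N_\nu)^{\frac12+\eps},
\qquad N_\nu=\min(N,\nu^{-\frac12}),
\label{sp2}
\end{align}
for $2\le N\le\infty$, $0<\nu\le\frac14$, and $T^{-1}\le t\le T$.
\end{theorem}

The proof is pathwise. It uses no invariant measure, and no information on the law of the solution at positive times.

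\begin{remark}
Taking $N=\infty$ in \eqref{sp2} and using the enstrophy balance, we obtain
\[
\|\om^\nu(t_1)\|_{L^2}^2=(\pi+o(1))\log\tfrac1\nu
\qquad\text{and}\qquad
\nu\int_{t_1}^{t_2}\|\nb\om^\nu\|_{L^2}^2\,dt=O\big((\log\tfrac1\nu)^{\frac12+\eps}\big)
\]
as $\nu\to0$, for fixed $0<t_1<t_2$. The estimates \eqref{sp1} and \eqref{sp2} are cumulative. They do not identify the enstrophy of a single dyadic shell, and they give no lower bound on the enstrophy flux.
\end{remark}

\subsection{Further remarks}

(i) We do not prove that the inviscid limit is unique. Uniqueness of weak solutions cannot be expected for all the data in Theorem \ref{THM:1}. Indeed, Choi \cite{Choi} and Coiculescu \cite{Coi} recently constructed distinct solutions on $\R^2$ with the same initial vorticity in $\bigcap_{1\le q<\infty}L^q$. Whether the limit is almost surely unique for \eqref{GFF} remains open.

\smallskip\noindent
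(ii) The linear ingredients of our argument are adaptations of known ones. Lemma \ref{LEM:flow} is a version of the estimate in \cite{CDL}, which builds on \cite{ALM}; see \cite{LL} for vector fields slightly outside the Sobolev classes. Its consequences for mixing by a given Sobolev vector field are studied in \cite{CDL, Seis, IKX, BN}, and it is combined with stochastic flows in \cite{CCS}. The passage from strong compactness to energy conservation follows \cite{CLLS, LMP}. The main new estimate is Proposition \ref{PROP:AC}, in which the regularity of the vector field is part of the conclusion.

\section{Preliminary lemmas}
\label{SEC:2}

We equip $\T^2$ with the normalized Lebesgue measure, denoted by $|\cdot|$, and identify functions on $\T^2$ with periodic functions on $\R^2$. We write $\jb{f,g}=\int_{\T^2}fg\,dx$ and $L^r_TL^q=L^r([0,T];L^q(\T^2))$. In Sections \ref{SEC:2} and \ref{SEC:3}, implicit constants depend only on the exponents unless we say otherwise.

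The operator $I_N$ is the convolution on $\R^2$ with $\rho_N=N^2\rho(N\,\cdot)$, where $\rho$ is an even Schwartz function with integral one. In particular, $I_N$ is self-adjoint and bounded on every $L^p(\T^2)$, uniformly in $N$. We often use the identity
\begin{align}
I_NI_L=I_N\qquad\text{for }L\ge2N.
\label{II}
\end{align}

A Borel map $\Phi:\R^2\to\R^2$ is called \emph{measure-preserving} if $\Phi(x)-x$ is periodic and the induced map on $\T^2$ preserves the Lebesgue measure. A \emph{measure-preserving flow} of a vector field $u$ is a jointly measurable family $\{\Phi_t\}_{t\ge0}$ of such maps for which, for almost every $x$,
\[
\Phi_t(x)=x+\int_0^tu(s,\Phi_s(x))\,ds\qquad\text{for all }t\ge0.
\]
This notion does not depend on the Borel representative of $u$.

\subsection{Tools from stochastic analysis}

We first locate the random data in the scale $X^{q,a}$.

\begin{lemma}\label{LEM:ran}
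Let $\om_0$ be as in \eqref{ran1} and \eqref{ran2}. Almost surely, $\om_0\in X^{q,a}$ for all $1<q<\infty$ and $a>\frac\kappa2$. If $c_n=|n|^{-1}$, then almost surely
\begin{align}
Z_N(\om_0)=2\pi\log N+O(1).
\label{Z0}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ran2}, the series \eqref{ran1} converges almost surely in $H^{-1}(\T^2)$. Set $L_k=\exp(2^k)$. Khintchine's inequality, applied at each $x$, gives $\E\|I_{L_k}\om_0\|_{L^q}^q\les2^{k\kappa q/2}$. Hence,
\[
\E\sum_{k=0}^\infty2^{-kaq}\|I_{L_k}\om_0\|_{L^q}^q<\infty.
\]
Given $N\ge2$, let $k$ be the least integer with $L_k\ge2N$. Then, $2^k\les\log N$, and $\|I_N\om_0\|_{L^q}\les\|I_{L_k}\om_0\|_{L^q}$ by \eqref{II}. Thus, $\om_0\in X^{q,a}$ almost surely. Since the spaces are nested, it suffices to consider countably many pairs $(q,a)$.

Let $c_n=|n|^{-1}$. After pairing $n$ with $-n$, the terms $|n|^{-2}(|g_n|^2-1)$ are independent and centered, with summable variances. Their sums over $\{|n|\le N\}$ therefore converge almost surely. Since $\sum_{0<|n|\le N}|n|^{-2}=2\pi\log N+O(1)$, we obtain \eqref{Z0}.
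\end{proof}

Let $u$ be a smooth divergence-free vector field on $[0,T]\times\T^2$, and let $\nu\ge0$. We denote by $S(t)f$ the solution to the \emph{linear} equation
\begin{align}
\dt\theta+u\cdot\nb\theta=\nu\Dl\theta,\qquad\theta|_{t=0}=f.
\label{lin}
\end{align}
Given a continuous path $\zeta:[0,T]\to\R^2$ with $\zeta_0=0$, define $\Phi^\zeta$ by
\begin{align}
\Phi^\zeta_t(x)=x+\int_0^tu(s,\Phi^\zeta_s(x))\,ds+\zeta_t.
\label{flow1}
\end{align}
Since $\Phi^\zeta_t-\zeta_t$ is the flow of the divergence-free field $u(t,\,\cdot+\zeta_t)$, each $\Phi_t^\zeta$ is a measure-preserving diffeomorphism. The following representation is classical.

\begin{lemma}\label{LEM:rep}
Let $\zeta=\sqrt{2\nu}\,W$, where $W$ is an auxiliary planar Brownian motion, and let $\E_W$ denote the expectation in $W$. Then, for smooth $f$ and $\varphi$,
\begin{align}
\jb{S(t)f,\varphi}=\E_W\jb{f,\varphi\circ\Phi^\zeta_t}.
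\label{rep}
\end{align}
In particular, $\|S(t)f\|_{L^q}\le\|f\|_{L^q}$ for $1\le q\le\infty$.
\end{lemma}

\begin{proof}
Let $\psi$ solve $\partial_s\psi+u\cdot\nb\psi+\nu\Dl\psi=0$ on $[0,t]$ with $\psi(t)=\varphi$. Then, $\jb{S(s)f,\psi(s)}$ is independent of $s$, and Ito's formula gives $\psi(0,x)=\E_W[\varphi(\Phi^\zeta_t(x))]$. The last claim follows by duality.
\end{proof}

\subsection{Velocity estimates}

Let $1<p<\infty$. We have the Calder\'on-Zygmund estimate $\|\nb u\|_{L^p}\les\|\om\|_{L^p}$ and the Bernstein estimate
\begin{align}
\|(I_{2N}-I_N)u\|_{L^p}\les N^{-1}\|(I_{2N}-I_N)\om\|_{L^p}.
\label{V0}
\end{align}
Summing \eqref{V0} over $N=2^jK$, we obtain
\begin{align}
\|(1-I_K)u\|_{L^p}\les\sum_{j=0}^\infty(2^jK)^{-1}\|I_{2^jK}\om\|_{L^p}.
\label{V1}
\end{align}
Let $\MM$ be the Hardy-Littlewood maximal operator, which is bounded on $L^p(\T^2)$. Every smooth periodic $v$ satisfies
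\begin{align}
|v(x)-v(y)|\le C_0|x-y|\big(\MM|\nb v|(x)+\MM|\nb v|(y)\big)
\label{V2}
\end{align}
for all $x,y\in\R^2$; see \cite[Appendix A]{CDL}.

Our velocities satisfy a useful bound of the form \eqref{V2} only above a given length scale $\dl$. We quantify this as follows. Let $u$ be an integrable Borel vector field on $[0,T]\times\T^2$. Given $\dl,\ld>0$, set
\begin{align}
\mu(u;\dl,\ld)=\inf\sum_{i=1}^2\Big(\frac{6}{\ld}\|G_i\|_{L^1_TL^{q_i}}\Big)^{q_i}.
\label{mu1}
\end{align}
The infimum is taken over $q_1,q_2\in[1,\infty)$ and Borel functions $G_1,G_2\ge0$ on $[0,T]\times\T^2$ such that $G=G_1+G_2$ satisfies
\begin{align}
|u(t,x)-u(t,y)|\le\big(G(t,x)+G(t,y)\big)\big(\dl+|x-y|\big)
\label{mu2}
\end{align}
for all $t\in[0,T]$ and $x,y\in\R^2$. As we will see, $\mu(u;\dl,\ld)$ bounds the proportion of pairs of particles whose distance grows from $\dl$ to $2\dl e^\ld$.

\begin{lemma}\label{LEM:mu}
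Let $1<p,q<\infty$ and $K\ge2$. Suppose that $I_K\om=\om_1+\om_2$, where $\om_1$ and $\om_2$ are smooth in $x$ and have mean zero. Then,
\begin{align}
\mu(u;\dl,\ld)\les\bigg(\frac{\|\om_1\|_{L^1_TL^q}}{\ld}\bigg)^q
+\bigg(\frac{\|\om_2\|_{L^1_TL^p}+\dl^{-1}\|(1-I_K)u\|_{L^1_TL^p}}{\ld}\bigg)^p.
\label{mu3}
\end{align}
Moreover, for $0<\dl\le\frac12$, we have
\begin{align}
\mu(u;\dl,\ld)\les\bigg(\frac{T(\log\dl^{-1})^a}{\ld}\sup_{0\le t\le T}\|\om(t)\|_{X^{q,a}}\bigg)^q.
\label{mu4}
\end{align}
\end{lemma}

\begin{proof}
Let $u_i=\nb^\perp\Dl^{-1}\om_i$. By \eqref{V2}, the condition \eqref{mu2} holds with
\[
G_1=C_0\MM|\nb u_1|\qquad\text{and}\qquad G_2=C_0\MM|\nb u_2|+\dl^{-1}|u-I_Ku|.
\]
This gives \eqref{mu3}. For \eqref{mu4}, take $K=\dl^{-1}$, $p=q$, and $\om_2=0$, and apply \eqref{V1}.
\end{proof}

\section{$I$-method for the vorticity equation}
\label{SEC:3}

This section contains the proof of Theorem \ref{THM:1}. Subsection \ref{SUBSEC:3.1} concerns a given vector field. The nonlinear argument is carried out in Subsection \ref{SUBSEC:3.2}.

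\subsection{Flow and commutator estimates}
\label{SUBSEC:3.1}

We begin with the estimate of Crippa and De~Lellis, in a form which also allows for the path $\zeta$ in \eqref{flow1}.

\begin{lemma}\label{LEM:flow}
Let $u$ and $v$ be integrable Borel vector fields on $[0,T]\times\T^2$. Let $\Phi_t$ and $\Psi_t$ be jointly measurable families of measure-preserving maps such that, for almost every $x$, the trajectories are continuous and
\begin{align}
\sup_{0\le t\le T}\bigg|\Phi_t(x)-\Psi_t(x)-\int_0^t\big(u(s,\Phi_s(x))-v(s,\Psi_s(x))\big)ds\bigg|\le\dl.
\label{F1}
\end{align}
Then, for every $\ld>0$,
\begin{align}
\Big|\Big\{\sup_{0\le t\le T}|\Phi_t-\Psi_t|>2\dl e^\ld\Big\}\Big|
\le\mu(u;\dl,\ld)+\frac{3}{\dl\ld}\|u-v\|_{L^1_TL^1}.
\label{F2}
\end{align}
\end{lemma}

\begin{proof}
Let $G=G_1+G_2$ satisfy \eqref{mu2}, with $G_i\in L^1_TL^{q_i}$. Denote the integral in \eqref{F1} by $D_t(x)$, and set $Y_t=2\dl+|D_t|$. Then, $Y_0=2\dl$ and $\dl+|\Phi_t-\Psi_t|\le Y_t$. By \eqref{mu2},
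\[
\dt Y_t\le\Big(G(t,\Phi_t)+G(t,\Psi_t)+\dl^{-1}|u-v|(t,\Psi_t)\Big)Y_t
\]
for almost every $t$. Gronwall's inequality yields $\sup_t|\Phi_t-\Psi_t|\le2\dl\exp(H_1+H_2+H_3)$, where
\[
H_i=\int_0^T\big(G_i(t,\Phi_t)+G_i(t,\Psi_t)\big)dt,\quad i=1,2,
\qquad
H_3=\dl^{-1}\int_0^T|u-v|(t,\Psi_t)\,dt.
\]
Since the maps preserve the measure, we have $\|H_i\|_{L^{q_i}}\le2\|G_i\|_{L^1_TL^{q_i}}$ for $i=1,2$ and $\|H_3\|_{L^1}=\dl^{-1}\|u-v\|_{L^1_TL^1}$. On the set in \eqref{F2}, one of the $H_i$ exceeds $\frac\ld3$. We conclude by Chebyshev's inequality and \eqref{mu1}.
\end{proof}

The next lemma converts closeness of trajectories into frequency localization.

\begin{lemma}\label{LEM:comp}
Let $1\le\al<\be\le\infty$, $N,L\ge1$, and $\dl,r>0$. Let $\Phi$ and $\Psi$ be measure-preserving maps. Then, we have
\begin{align}
\|(I_N\varphi)\circ\Phi-(I_N\varphi)\circ\Psi\|_{L^\al}
&\les\Big(Nr+\big|\{|\Phi-\Psi|>r\}\big|^{\frac1\al-\frac1\be}\Big)\|\varphi\|_{L^\be},
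\label{C1}\\
\big\|(1-I_L)\big((I_N\varphi)\circ\Phi\big)\big\|_{L^\al}
&\les\Big(Nr+(L\dl)^{-1}+m^{\frac1\al-\frac1\be}\Big)\|\varphi\|_{L^\be},
\label{C2}
\end{align}
where $m=\sup_{|h|\le\dl}\big|\{x:|\Phi(x)-\Phi(x-h)|>r\}\big|$.
\end{lemma}

\begin{proof}
Both bounds are trivial for $Nr>1$. Let $Nr\le1$ and $\psi=I_N\varphi$. For $|y|\le r$, we have
\[
|\rho_N(z+y)-\rho_N(z)|\les Nr\cdot N^2(1+N|z|)^{-3}.
\]
Hence, $\psi^*(x)=\sup_{|y|\le r}|\psi(x+y)-\psi(x)|$ satisfies $\|\psi^*\|_{L^\be}\les Nr\|\varphi\|_{L^\be}$. On the set $\{|\Phi-\Psi|\le r\}$, we have $|\psi\circ\Phi-\psi\circ\Psi|\le\psi^*\circ\Phi$. On its complement, we use H\"older's inequality and $\|\psi\circ\Phi-\psi\circ\Psi\|_{L^\be}\les\|\varphi\|_{L^\be}$. This proves \eqref{C1}.

For \eqref{C2}, we write
\[
(1-I_L)(\psi\circ\Phi)(x)=\int_{\R^2}\rho_L(h)\big(\psi(\Phi(x))-\psi(\Phi(x-h))\big)dh.
\]
For $|h|\le\dl$, we apply \eqref{C1} with $\Psi=\Phi(\,\cdot-h)$. For the remaining part, we use $\int_{|h|>\dl}|\rho_L(h)|\,dh\les(L\dl)^{-1}$.
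\end{proof}

We now estimate $I_NS(t)(1-I_L)$. By \eqref{II}, this operator equals $I_N[I_L,S(t)]$ when $L\ge2N$, so the following lemma takes the place of the usual commutator estimate in the $I$-method.

\begin{lemma}\label{LEM:comm}
Let $u$ be a smooth divergence-free vector field on $[0,T]\times\T^2$, and let $S(t)$ be as in \eqref{lin}. Given $N\ge2$ and $\ld>0$, set
\[
L=e^{3\ld}N\qquad\text{and}\qquad\dl=e^\ld L^{-1}.
\]
Then, for $1<p<q<\infty$ and smooth $f$, we have
\begin{align*}
\|I_NS(t)(1-I_L)f\|_{L^p}\les\Big(e^{-\ld}+\mu(u;\dl,\ld)^{\frac1p-\frac1q}\Big)\|f\|_{L^q},
\end{align*}
uniformly in $\nu\ge0$ and $0\le t\le T$.
\end{lemma}

\begin{proof}
By \eqref{rep},
\[
\jb{I_NS(t)(1-I_L)f,\varphi}=\E_W\big\langle f,(1-I_L)\big((I_N\varphi)\circ\Phi^\zeta_t\big)\big\rangle.
\]
Fix the path $\zeta$ and let $|h|\le\dl$. The maps $\Phi^\zeta_t$ and $\Phi^\zeta_t(\,\cdot-h)$ satisfy \eqref{F1} with $v=u$, since $\zeta$ cancels in their difference. Set $r=2\dl e^\ld$. By Lemma \ref{LEM:flow}, the quantity $m$ in Lemma~\ref{LEM:comp} is at most $\mu(u;\dl,\ld)$. Moreover, $Nr=2e^{-\ld}$ and $(L\dl)^{-1}=e^{-\ld}$. The claim follows from \eqref{C2} with $(\al,\be)=(q',p')$ and duality.
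\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}
\label{SUBSEC:3.2}

Let $p$, $q$, and $a$ be as in Theorem \ref{THM:1}, and set
\[
\g=1-a-\frac pq>0.
\]
The core of the proof is the following almost conservation law.

\begin{proposition}\label{PROP:AC}
Let $\om$ be the smooth solution to \eqref{E1} with $\nu\ge0$, where $\om(0)$ is a trigonometric polynomial with $\|\om(0)\|_{X^{q,a}}\le A$. Let $S(t)$ be the solution operator of \eqref{lin} associated with its velocity. Then,
\begin{align}
\sup_{0\le t\le T}\big\|I_N\big(\om(t)-S(t)I_{N^4}\om(0)\big)\big\|_{L^p}
\les A(1+AT)^{\frac qp-1}(\log N)^{-\g}
\label{AC}
\end{align}
for all $N\ge2$ and $T>0$. The implicit constant depends only on $p$, $q$, and $a$.
\end{proposition}

\begin{proof}
We may assume $A>0$. Define $N_k$ by \eqref{Nk} with $N_0=N$, and set
\[
\ld_k=\log N_k=4^k\log N\ge\log2.
\]
For $k\ge0$, define
\begin{align*}
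b_k=\sup_{0\le t\le T}\big\|I_{N_k}S(t)(I_{N_{k+2}}-I_{N_{k+1}})\om(0)\big\|_{L^p}
\qquad\text{and}\qquad B_k=\sum_{m\ge k}b_m.
\end{align*}
Only finitely many $b_k$ are nonzero, because $\om(0)$ is a trigonometric polynomial. Thus, $B_k$ is finite and non-increasing in $k$.

\medskip\noindent
$\bullet$ \textbf{Step 1:} \textit{The vorticity in terms of $B_k$.}
Since $\om(t)=S(t)\om(0)$, we have
\begin{align}
I_{N_k}\om(t)=I_{N_k}S(t)I_{N_{k+1}}\om(0)+R_k(t),
\label{K1}
\end{align}
where
\[
R_k(t)=\sum_{m\ge k}I_{N_k}S(t)(I_{N_{m+2}}-I_{N_{m+1}})\om(0).
\]
By \eqref{II}, $I_{N_k}=I_{N_k}I_{N_m}$ for $m>k$. Together with Lemma \ref{LEM:rep}, this gives
\begin{align}
\|I_{N_k}S(t)I_{N_{k+1}}\om(0)\|_{L^q}\les A\ld_k^a
\qquad\text{and}\qquad\|R_k(t)\|_{L^p}\les B_k
\label{K2}
\end{align}
for $0\le t\le T$.

Given $K\ge N_{k+1}$, let $m$ be the least integer with $N_m\ge2K$. Then, $m\ge k+2$ and $\ld_m\le8\log K$. It follows from \eqref{II}, \eqref{K1}, and \eqref{K2} that
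\[
\|I_K\om(t)\|_{L^p}\les\|I_{N_m}\om(t)\|_{L^p}\les A(\log K)^a+B_{k+1}.
\]
Inserting this in \eqref{V1}, we obtain
\begin{align}
\|(1-I_{N_{k+1}})u(t)\|_{L^p}\les N_k^{-4}\big(A\ld_k^a+B_{k+1}\big)\les N_k^{-3}(A+B_{k+1}).
\label{K3}
\end{align}

\medskip\noindent
$\bullet$ \textbf{Step 2:} \textit{The bound on $b_k$ in terms of $B_{k+1}$.}
Set $D_k=1+A^{-1}B_k$. We apply \eqref{mu3} with $K=N_{k+1}$, using the decomposition \eqref{K1} at the index $k+1$. By \eqref{K2} and \eqref{K3},
\begin{align}
\mu(u;N_k^{-3},\ld_k)\les\big(AT\ld_k^{a-1}\big)^q+\big(ATD_{k+1}\ld_k^{-1}\big)^p.
\label{K4}
\end{align}
By \eqref{II}, we have $(I_{N_{k+2}}-I_{N_{k+1}})\om(0)=(1-I_{N_{k+1}})f$ with $f=I_{N_{k+2}}\om(0)$, and $\|f\|_{L^q}\les A\ld_k^a$. We now use Lemma \ref{LEM:comm} with $(N,\ld)=(N_k,\ld_k)$, for which $L=N_{k+1}$ and $\dl=N_k^{-3}$. In view of \eqref{K4}, this yields
\begin{align}
b_k\les A\ld_k^a\Big\{N_k^{-1}+\big(AT\ld_k^{a-1}\big)^{\frac qp-1}+\big(ATD_{k+1}\ld_k^{-1}\big)^{1-\frac pq}\Big\}.
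\label{K5}
\end{align}
The total powers of $\ld_k$ in the second and third terms are
\[
a+(a-1)\Big(\frac qp-1\Big)=-\frac qp\,\g\le-\g
\qquad\text{and}\qquad a-1+\frac pq=-\g,
\]
respectively. Also, $\ld_k^aN_k^{-1}\les\ld_k^{-\g}$. With $H=(1+AT)^{\frac qp-1}$, we conclude from \eqref{K5} that
\begin{align}
D_k-D_{k+1}=A^{-1}b_k\les\ld_k^{-\g}\Big\{H+(ATD_{k+1})^{1-\frac pq}\Big\}.
\label{K6}
\end{align}

\medskip\noindent
$\bullet$ \textbf{Step 3:} \textit{Summation in $k$.}
Since $D_{k+1}\le D_0$ and $\sum_k\ld_k^{-\g}\les(\log N)^{-\g}$, the bound \eqref{K6} gives
\begin{align}
D_0-1\les(\log N)^{-\g}\Big\{H+(ATD_0)^{1-\frac pq}\Big\}.
\label{K7}
\end{align}
By Young's inequality, $(ATD_0)^{1-\frac pq}\le\eps D_0+C_\eps(AT)^{\frac qp-1}$ for any $\eps>0$. As $D_0$ is finite, \eqref{K7} implies $D_0\les H$. Consequently,
\[
(ATD_0)^{1-\frac pq}\les(1+AT)^{\frac qp(1-\frac pq)}=H.
\]
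Using \eqref{K7} once more, we obtain $B_0\les AH(\log N)^{-\g}$. By \eqref{K1} and \eqref{K2} with $k=0$, this proves \eqref{AC}.
\end{proof}

We prove the three parts of Theorem \ref{THM:1} in order. We will use the classical stability of two-dimensional Leray solutions with respect to their $L^2$ data (see \cite{Lions}): for fixed $\nu>0$,
\begin{align}
u^{\nu,M}\longrightarrow u^{\nu,\infty}\quad\text{in }C(\R_+;L^2(\T^2))\quad\text{as }M\to\infty.
\label{Ler}
\end{align}

\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(i)}]
Let $M<\infty$. Since $\|I_M\om_0\|_{X^{q,a}}\les A$, Proposition \ref{PROP:AC} and Lemma \ref{LEM:rep} give
\[
\|I_N\om^{\nu,M}(t)\|_{L^p}\les A(\log N)^a+A(1+At)^{\frac qp-1}(\log N)^{-\g}
\]
for all $N\ge2$. This implies \eqref{main1}. Since $I_N$ has finite rank, the case $M=\infty$ follows from \eqref{Ler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(ii)}]
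Fix $T>0$ and $s<1$. By \eqref{main1} and \eqref{V0},
\[
\sup_{0\le t\le T}\|(1-I_K)u^{\nu,M}(t)\|_{W^{s,p}}\le C(A,T,s)K^{s-1}(\log K)^a,
\]
which tends to zero as $K\to\infty$. The energy inequality gives $\|u^{\nu,M}(t)\|_{L^2}\le\|u_0\|_{L^2}$. Hence, by the equation, each Fourier coefficient of $u^{\nu,M}$ is bounded and Lipschitz in $t$, uniformly in $\nu$ and $M$. The Arzel\`a-Ascoli theorem yields precompactness in $C([0,T];W^{s,p})$. Since $p>1$, we have $W^{s,p}(\T^2)\subset L^2(\T^2)$ for $s$ close to $1$. This proves the first claim.

Let $u=\lim u^{\nu_j,M_j}$ be an inviscid limit. By \eqref{Ler} and a diagonal argument, we may assume that every $M_j$ is finite. We write $u^j=u^{\nu_j,M_j}$. Since $u^j\otimes u^j\to u\otimes u$ in $C(\R_+;L^1)$, the limit is a weak solution to the Euler equations with $u(0)=u_0$. The bound \eqref{main1} passes to the limit for each $N$.

It remains to prove the conservation of energy. We have
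\[
\frac12\frac d{dt}\|u^j\|_{L^2}^2=-\nu_j\|\om^j\|_{L^2}^2
\qquad\text{and}\qquad
\frac12\frac d{dt}\|\om^j\|_{L^2}^2=-\nu_j\|\nb\om^j\|_{L^2}^2.
\]
Fix $0<\tau<T$. Since $\|\om^j\|_{L^2}$ is non-increasing, these identities give
\begin{align}
4\tau\nu_j^2\int_\tau^T\|\nb\om^j\|_{L^2}^2\,dt\le2\tau\nu_j\|\om^j(\tau)\|_{L^2}^2\le\|u_0\|_{L^2}^2.
\label{EN1}
\end{align}
By splitting the Fourier series at $|n|=2K$, we have
\[
\|\om^j\|_{L^2}^2\le4K^2\|u^j\|_{L^2}^2+\|(1-I_K)u^j\|_{L^2}\|\nb\om^j\|_{L^2}.
\]
Together with \eqref{EN1} and the Cauchy-Schwarz inequality in $t$, this yields
\[
\nu_j\int_\tau^T\|\om^j\|_{L^2}^2\,dt\le4\nu_jTK^2\|u_0\|_{L^2}^2
+\Big(\frac T{4\tau}\Big)^{\frac12}\|u_0\|_{L^2}\|(1-I_K)u^j\|_{L^\infty_TL^2}.
\]
The right-hand side vanishes as $j\to\infty$ and then $K\to\infty$. Hence, $\|u(T)\|_{L^2}=\|u(\tau)\|_{L^2}$. We conclude by letting $\tau\to0$.
\end{proof}

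\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(iii)}]
Let $u^j\to u$ be as above, and fix $T>0$. By \eqref{main1} and \eqref{mu4}, with $p$ in place of $q$, we have
\begin{align}
\mu\big(v;\dl,\tfrac12\log\dl^{-1}\big)\le C(A,T)(\log\dl^{-1})^{(a-1)p}=:\eta(\dl)
\label{L1}
\end{align}
for $0<\dl\le\frac12$, where $v$ is either $u$ or any of the $u^j$. Note that $\eta(\dl)\to0$ as $\dl\to0$.

If $\Phi$ and $\Psi$ are two measure-preserving flows of $u$, then \eqref{F1} holds with $v=u$ for every $\dl$. By Lemma \ref{LEM:flow} and \eqref{L1}, we have $\sup_{t\le T}|\Phi_t-\Psi_t|\le2\sqrt\dl$ outside a set of measure $\eta(\dl)$. This proves uniqueness.

Let $\Psi^j_t$ be the classical flow of $u^j$. In the same way,
\[
\limsup_{i,j\to\infty}\Big|\Big\{\sup_{0\le t\le T}|\Psi^i_t-\Psi^j_t|>2\sqrt\dl\Big\}\Big|\le\eta(\dl).
\]
Thus, $\Psi^j$ converges in measure, as a function of $x$ with values in $C([0,T];\R^2)$, to some limit $\Phi$. For continuous $f$ on $\T^2$, we have $f\circ\Psi^j_t\to f\circ\Phi_t$ in $L^2$, and hence $\Phi_t$ is measure-preserving. By density, this convergence extends to all $f\in L^2(\T^2)$. It follows that $u^j(t,\Psi^j_t)\to u(t,\Phi_t)$ in $L^2([0,T]\times\T^2)$, so that $\Phi$ is a flow of $u$ on $[0,T]$. By uniqueness, the flows obtained for different $T$ agree.

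For fixed $t$, the inverse $(\Psi_t^j)^{-1}$ is the time-$t$ map of the flow of $s\mapsto-u^j(t-s)$. These vector fields also satisfy \eqref{L1} on $[0,t]$. Hence, $(\Psi_t^j)^{-1}$ converges in measure to a measure-preserving map. The operators of composition with $\Psi^j_t$ and with $(\Psi^j_t)^{-1}$ are mutually inverse isometries of $L^2$, and both converge strongly. Their limits are therefore mutually inverse, which shows that $\Phi_t$ is invertible up to null sets.

Let $\Phi^j$ be the flow \eqref{flow1} of $u^j$ with $\zeta=\sqrt{2\nu_j}\,W$, and let $S^j(t)$ be the corresponding solution operator. For fixed $\dl$, the event $\{\sup_{t\le T}|\zeta_t|\le\dl\}$ has probability tending to one. On this event, $\Phi^j$ and $\Psi^j$ satisfy \eqref{F1}, with both vector fields equal to $u^j$. By Lemma \ref{LEM:flow} and \eqref{L1}, $\Phi^j_t\to\Phi_t$ in measure with respect to $(W,x)$. Then, \eqref{rep} shows that $S^j(t)f\to f\circ\Phi_t^{-1}$ in the sense of distributions for each smooth $f$.

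Since $I_{N^4}\om^j(0)=I_{N^4}\om_0$ for large $j$, we can pass to the limit in \eqref{AC} and obtain
\begin{align}
\|I_NF_N\|_{L^p}\le C(A,T)(\log N)^{-\g},
\qquad F_N=\om(t)-(I_{N^4}\om_0)\circ\Phi_t^{-1}.
\label{L2}
\end{align}
The $H^{-1}$-norm of $F_N$ is $O((\log N)^a)$, since $L^q(\T^2)\subset H^{-1}(\T^2)$. For smooth $\varphi$, we have $\|(1-I_N)\varphi\|_{H^1}=O(N^{-1})$. Together with \eqref{L2}, this gives
\[
\jb{F_N,\varphi}=\jb{I_NF_N,\varphi}+\jb{F_N,(1-I_N)\varphi}\longrightarrow0
\]
as $N\to\infty$. This proves \eqref{main2}.
\end{proof}

\section{Almost sure persistence of the Kraichnan-Batchelor spectrum}
\label{SEC:4}

When all Lebesgue exponents are available, the gap between $N$ and $N^4$ in Proposition~\ref{PROP:AC} can be narrowed to a factor $N^{o(1)}$. We prove this deterministically, and then apply it to the random data.

Fix $0\le a<b<1$ and $T\ge1$, and suppose that
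\begin{align}
\om_0\in X^{q,a}\qquad\text{for every }1<q<\infty.
\label{S0}
\end{align}
In this section, implicit constants may depend on $\om_0$, $a$, $b$, and $T$, but not on $\nu$, $M$, or the frequency parameters. Until the proof of Theorem \ref{THM:2}, we write $\om=\om^{\nu,M}$ with $M$ finite. By Theorem \ref{THM:1}\,(i), applied with a sufficiently large exponent for the data,
\begin{align}
\sup_{0\le t\le T}\|\om(t)\|_{X^{q,a}}\les_q1\qquad\text{for every }1<q<\infty.
\label{S1}
\end{align}

\begin{proposition}\label{PROP:Z}
Set $R=\exp((\log N)^b)$. There exists $N_*=N_*(\om_0,a,b,T)$ such that, for $N\ge N_*$, $N^2\le M<\infty$, and $0\le t\le T$, we have
\begin{align}
Z_N(\om(t))&\le Z_{RN}(\om_0)+1&&\text{if }0\le\nu\le1,
\label{S2}\\
Z_N(\om(t))&\ge Z_{N/R}(\om_0)-1&&\text{if }0\le\nu\le N^{-2}.
\label{S3}
\end{align}
\end{proposition}

\begin{proof}
We take $N$ so large that $4\le R\le N^{\frac12}$. Choose $q$ with $(b-a)q\ge16$. By \eqref{mu4} and \eqref{S1},
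\begin{align}
e^{-\ld}+\mu(u;\dl,\ld)^{\frac14}\les(\log L)^{-4}
\qquad\text{if }L^{-1}\le\dl\le\tfrac12\ \text{ and }\ \ld\ges(\log L)^b.
\label{S4}
\end{align}
Let $\PP_N$ be the sharp projection onto $\{|n|\le N\}$, so that $Z_N(\om)=\|\PP_N\om\|_{L^2}^2$.

\medskip\noindent
$\bullet$ \textbf{Step 1:} \textit{The upper bound.}
Given $L\ge\frac12RN$, define $\ld$ by $L=e^{3\ld}N$. If $L\le N^2$, then $3\ld\ge\log\frac R2\ge\frac12(\log N)^b$. If $L\ge N^2$, then $3\ld\ge\frac12\log L$. In both cases, $\ld\ges(\log L)^b$. Thus, Lemma \ref{LEM:comm} with the exponents $2$ and $4$, together with \eqref{S4}, gives
\begin{align}
\|I_NS(t)(1-I_L)f\|_{L^2}\les(\log L)^{-4}\|f\|_{L^4}.
\label{S5}
\end{align}
Set $L_0=\frac12RN$, $L_{k+1}=L_k^2$, and $f_+=I_{L_0}\om_0$. Since $M\ge2L_0$, we have
\[
\om(0)=f_++\sum_{k=0}^\infty(1-I_{L_k})I_{L_{k+1}}\om(0),
\]
where $\|I_{L_{k+1}}\om(0)\|_{L^4}\les\log L_k$. Applying \eqref{S5} to each term and using $\PP_N=\PP_NI_N$, we obtain
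\begin{align}
\|\PP_N(\om(t)-S(t)f_+)\|_{L^2}\les\sum_{k=0}^\infty(\log L_k)^{-3}\les(\log N)^{-3}.
\label{S6}
\end{align}
Moreover, $\|S(t)f_+\|_{L^2}\le\|f_+\|_{L^2}\les\log N$ and $\|f_+\|_{L^2}^2\le Z_{RN}(\om_0)$. Hence,
\[
Z_N(\om(t))\le Z_{RN}(\om_0)+O((\log N)^{-2}),
\]
which gives \eqref{S2} for large $N$.

\medskip\noindent
$\bullet$ \textbf{Step 2:} \textit{The lower bound.}
Let $\Psi_t$ be the classical flow of $u$, and let $\Phi_t=\Phi_t^\zeta$ with $\zeta=\sqrt{2\nu}\,W$. We will test $\om(t)$ against
\[
F=f_-\circ\Psi_t^{-1},\qquad\text{where }f_-=I_{N/R}\,\om_0=I_{N/R}(I_N\om_0).
\]
Define $\ld$, $\dl$, and $r$ by
\[
e^{3\ld}=R,\qquad\dl=e^\ld N^{-1},\qquad r=2\dl e^\ld.
\]
Then, $\frac NR\,r=2e^{-\ld}$, and \eqref{S4} holds with $L=N$.

For $0\le s\le t$, the maps $\Phi_{t-s}\circ\Phi_t^{-1}$ solve \eqref{flow1} with the vector field $-u(t-s)$ and the path $\zeta_{t-s}-\zeta_t$. The same holds for $\Psi_{t-s}\circ\Psi_t^{-1}$ with the zero path. Reversing time in this way does not increase $\mu$. Hence, by Lemma \ref{LEM:flow},
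\begin{align}
\sup_{|h|\le\dl}\big|\{|\Psi_t^{-1}-\Psi_t^{-1}(\,\cdot-h)|>r\}\big|&\le\mu(u;\dl,\ld),
\label{S7}\\
\big|\{|\Phi_t^{-1}-\Psi_t^{-1}|>r\}\big|&\le\mu(u;\dl,\ld)\quad\text{on }\Sigma,
\label{S8}
\end{align}
where $\Sigma$ is the event $\{\sup_{s\le T}|\zeta_s|\le\frac\dl2\}$. By Doob's inequality and $\nu\le N^{-2}$, the complement of $\Sigma$ has probability $O(\nu\dl^{-2})=O(e^{-2\ld})$.

We apply Lemma \ref{LEM:comp} with $(\al,\be)=(2,4)$ and $\varphi=I_N\om_0$, and with $(\frac NR,\frac N2)$ in place of $(N,L)$. From \eqref{C2}, \eqref{S7}, and \eqref{S4}, we have
\begin{align}
\|(1-\PP_N)F\|_{L^2}\le\|(1-I_{N/2})F\|_{L^2}\les(\log N)^{-3}.
\label{S9}
\end{align}
Next, we use \eqref{C1} and \eqref{S8} on $\Sigma$, and the trivial bound $2\|f_-\|_{L^2}\les\log N$ on its complement. This gives
\begin{align}
\E_W\|F\circ\Phi_t-f_-\|_{L^2}=\E_W\|f_-\circ\Psi_t^{-1}-f_-\circ\Phi_t^{-1}\|_{L^2}\les(\log N)^{-3}.
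\label{S10}
\end{align}
Using \eqref{S6} and \eqref{S9}, then \eqref{rep}, and finally \eqref{S10}, we obtain
\begin{align*}
\jb{\PP_N\om(t),F}
&=\jb{S(t)f_+,F}+O((\log N)^{-2})\\
&=\E_W\jb{f_+,F\circ\Phi_t}+O((\log N)^{-2})\\
&=\jb{f_+,f_-}+O((\log N)^{-2}).
\end{align*}
Since $L_0\ge\frac{2N}R$ and $0\le\chi\le1$, we have $\jb{f_+,f_-}\ge\|f_-\|_{L^2}^2\ge Z_{N/R}(\om_0)$. As $\|F\|_{L^2}=\|f_-\|_{L^2}$, it follows that
\[
Z_N(\om(t))\ge2\jb{\PP_N\om(t),F}-\|F\|_{L^2}^2\ge Z_{N/R}(\om_0)-O((\log N)^{-2}).
\]
This gives \eqref{S3} for large $N$.
\end{proof}

Beyond the frequency $\nu^{-\frac12}$, the viscosity dominates, and the commutator estimate of DiPerna and Lions \cite{DL} is sufficient.

\begin{lemma}\label{LEM:diss}
For $0<\nu\le1$, $N\ge2$, and $T^{-1}\le t\le T$, we have
\begin{align*}
\|(1-I_N)\om(t)\|_{L^2}\les\frac{(\log N)^2}{\nu N^2}.
\end{align*}
\end{lemma}

\begin{proof}
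Let $Q_N=I_{2N}-I_N$, with kernel $k_N=\rho_{2N}-\rho_N$. Set $v=I_{N^4}u$ and $w=I_{N^4}\om$. Then, $Q_Nw=Q_N\om$, and \eqref{E1} gives
\begin{align}
(\dt+v\cdot\nb-\nu\Dl)Q_N\om=[v\cdot\nb,Q_N]w+Q_N\curl\dv(v\otimes v-u\otimes u).
\label{D1}
\end{align}
By \eqref{V1} and \eqref{S1}, the $L^2$-norm of the last term is at most
\[
CN^2\|u-v\|_{L^4}\|u\|_{L^4}\les N^{-2}\log N.
\]
Since $\dv v=0$, we have
\[
[v\cdot\nb,Q_N]w(x)=\int_{\R^2}\nb k_N(h)\cdot\big(v(x)-v(x-h)\big)w(x-h)\,dh.
\]
As $\int|h||\nb k_N(h)|\,dh\les1$, the $L^2$-norm of this term is at most $C\|\nb v\|_{L^4}\|w\|_{L^4}\les(\log N)^2$. The function $Q_N\om$ has frequencies in $\{|n|\ge N\}$. Therefore, the $L^2$ energy estimate for \eqref{D1} yields
\[
\|Q_N\om(t)\|_{L^2}\les e^{-\nu N^2t}\log N+\frac{(\log N)^2}{\nu N^2}\les\frac{(\log N)^2}{\nu N^2}
\]
for $T^{-1}\le t\le T$. The lemma follows by summing this bound over the frequencies $2^jN$, $j\ge0$.
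\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
We fix a realization of $\om_0$ for which the conclusions of Lemma \ref{LEM:ran} hold. Then, \eqref{S0} holds for every $a\in(\frac\kappa2,1)$, and Theorem \ref{THM:1} applies with arbitrarily large $p$. Part (i) follows from the embedding $W^{s,p}(\T^2)\subset C^\al(\T^2)$ for $0<\al<s-\frac2p$.

For Part (ii), we may assume $\eps<\frac12$. We take $\frac12<a<b=\frac12+\eps$. By \eqref{Z0},
\begin{align}
Z_{R^{\pm1}N}(\om_0)=2\pi\log N+O((\log N)^b).
\label{D2}
\end{align}
For finite $N$, the quantity $Z_N$ involves finitely many Fourier coefficients. Recall also that every inviscid limit is attained along a sequence with finite $M_j$. Hence, \eqref{S2} and \eqref{S3} hold for every inviscid limit. Together with \eqref{D2}, this proves \eqref{sp1} for $N\ge N_*$. For $N<N_*$, it suffices to note that $Z_N(\om(t))\le N^2\|u_0\|_{L^2}^2$.

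By \eqref{Ler}, Proposition \ref{PROP:Z} also holds for $\om^\nu$, and so does Lemma \ref{LEM:diss} by Fatou's lemma. The preceding argument then gives \eqref{sp2} for $N\le\nu^{-\frac12}$.

Finally, let $\nu^{-\frac12}<N\le\infty$, so that $N_\nu=\nu^{-\frac12}$. The lower bound in \eqref{sp2} follows from the monotonicity of $Z_N$ in $N$. For the upper bound, set
\[
K=\max\big(N_*,\nu^{-\frac12}\log\tfrac1\nu\big).
\]
Lemma \ref{LEM:diss} gives $\|(1-I_K)\om^\nu(t)\|_{L^2}\les1$. Hence, by \eqref{S2} and \eqref{D2} at the frequency $2K$,
\[
Z_N(\om^\nu(t))\le Z_{2K}(\om^\nu(t))+O(1)\le2\pi\log K+O((\log K)^b).
\]
Since $\log K=\log N_\nu+O((\log N_\nu)^b)$, this completes the proof of \eqref{sp2}.
\end{proof}

\end{document}
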